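\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{mydef}{Definition}
\newtheorem{mylem}{Lemma}
\newtheorem{mythm}{Theorem}
\DeclareMathOperator{\gap}{gap}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eop}{\begin{flushright}$\Box$\end{flushright}}
\title{Irrational exponents for hypergraph Tur\'an problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\paragraph*{Abstract\\}

We prove that for every $k\geq 3$, every real algebraic number $\xi$ and every sufficiently large integer $N$, there is a single $k$-hypergraph $F$ with $ex(n,F)=n^{k-2/(N+\xi)+o(1)}$. Thus the analogue of the Erd\H{o}s--Simonovits conjecture that Tur\'an exponents are rational fails in every uniformity $k\geq 3$, and already for one forbidden triple system. We also prove that no algorithm can decide whether a given triple system has a given exponent.

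\section{Introduction}

\paragraph{Definitions:}

In a \emph{$k$-hypergraph} every edge is a set of $k$ vertices. The hypergraph is \emph{$k$-partite} if it has a \emph{colouring}, by which we mean a map from its vertices to $[k]=\{1,\dots,k\}$ that is injective on every edge. The \emph{link} of a set $S$ of vertices consists of the sets $e\setminus S$, where $e$ is an edge containing $S$.

We write $e(G)$ for the number of edges of $G$, and $ex(n,F)$ for the largest value of $e(G)$ among $n$-vertex $k$-hypergraphs with no copy of $F$. We say that $F$ has \emph{exponent} $\alpha$ if $ex(n,F)=n^{\alpha+o(1)}$.\\

Erd\H{o}s and Simonovits made two conjectures about which exponents occur for graphs (see \cite{FS}). The first says that every bipartite graph $F$ satisfies $ex(n,F)=\Theta(n^\alpha)$ for some rational $\alpha$. The second says that every rational in $[1,2]$ arises in this way.

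The second conjecture and its hypergraph versions are now well understood. In 1986, Frankl \cite{Frankl} realised every rational $\alpha\geq1$ by a finite family of hypergraphs whose uniformity depends on $\alpha$. In 2015, Bukh and Conlon \cite{BC} realised every rational in $[1,2]$ by a finite family of graphs, and in 2016 Fitch \cite{Fitch} did the same for $[1,k]$ and $k$-hypergraphs. In 2026 the conjecture itself was proved by the model GPT-6 Astra; see Conlon et al.\ \cite{CJ}. Liu and Dai \cite{LD} then realised every rational in $[k-1,k]$ by a single $k$-hypergraph.

As for the first conjecture, it has been known since the theorem of Ruzsa and Szemer\'edi \cite{RS} that the Tur\'an number of a family of hypergraphs need not have order exactly $n^\alpha$. F\"uredi and Gerbner \cite{FG} give such examples with one forbidden hypergraph. But these examples only miss an integer power of $n$ by a factor $n^{o(1)}$. They leave open whether the exponent itself has to be rational, and we know of no published example in which it is not. We show that it need not be, for one forbidden hypergraph of any uniformity above 2.

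\begin{mythm}
Let $k\geq3$ and let $\xi$ be a real algebraic number. For every sufficiently large integer $N$ there is a $k$-partite $k$-hypergraph $F$ with
\[ex(n,F)=n^{k-\frac{2}{N+\xi}+o(1)}.\]
\end{mythm}

In particular, every real number field is generated by the exponent of some triple system. The same construction shows that exponents cannot be computed.

\begin{mythm}
Fix $k\geq3$. There is no algorithm which, given a $k$-partite $k$-hypergraph $F$ and a rational $\alpha$, decides whether $F$ has exponent $\alpha$.
\end{mythm}

Theorem 2 relies on a theorem of Yashfe \cite{Yashfe} about matroids. Kupavskii and Terekhov \cite{KT} have used that theorem to show that the exponents of certain intersection problems cannot be computed exactly; there the uniformity is unbounded. For non-degenerate problems, Li and Liu \cite{LL} proved that exact comparison of Tur\'an densities is undecidable.\\

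Section 2 is the source of the irrational number. We find a finite list of independence and dependence conditions on random variables which forces their entropies into prescribed algebraic ratios.

Section 3 builds $F$. The conditions are encoded in rooted 3-hypergraphs, and powers of these give finitely many \emph{pieces}. The pieces are joined by a colouring gadget. It ensures that in any embedding of $F$, each possible way of assigning roles to the parts of the host is used by at least one piece.

Section 4 proves the lower bound. Using random polynomials, we build a hypergraph that contains no piece under one particular assignment of roles.

Section 5 proves the upper bound. In a denser hypergraph, every assignment of roles admits some piece, and some assignment admits every piece. This is exactly what is needed to embed $F$. Section 6 proves Theorem 2.

Rooted powers and random polynomials come from \cite{Bukh,BC,Fitch}. The entropy of randomly grown hypertrees is used as in \cite{Szegedy,Fitch}. Conditionally independent copies of a system of random variables go back to Zhang and Yeung \cite{ZY}, and the encoding of a linear map by dependence conditions is the one underlying Dowling geometries (see \cite{Yashfe}).

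\paragraph{Notation:\\}

Logarithms are in base 2. For $S\subseteq[m]$, $\one_S$ is its indicator vector, and $\one=\one_{[m]}$. For a vector $c$ we put $c(S)=\sum_{j\in S}c_j$, and for variables $V_1,\dots,V_m$ we put $V_S=(V_j)_{j\in S}$. Vectors are compared coordinatewise.

The constant in an exponent $O(1/N)$ never depends on $N$. Other implied constants may depend on $N$, but not on $n$, which is always taken to be large.

\subsection*{Entropy}

We use the basic properties of entropy $H$ and mutual information $I$, and in particular the following one. If $Y'$ is conditionally independent of $(A,A')$ given $X$, and $Y$ is a function of $Y'$, then
\begin{equation}\label{dim}
I(X;A\mid A',Y')\leq I(X;A\mid A',Y).
\end{equation}
So conditionally independent observations of $X$ give at most the sum of their separate informations. We also need one result from information theory.

\begin{mylem} (Strong functional representation lemma, Theorem 1 in \cite{LE})
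For finitely valued random variables $X,Y$, there is a finitely valued $U$, independent of $X$, such that $Y$ is a function of $(X,U)$ and $I(X;U\mid Y)\leq\log(I(X;Y)+1)+4$.
\end{mylem}

\section{The template}

\begin{mydef}
A \emph{template} consists of a set $[m]$ of \emph{features}, a family $\cJ$ of \emph{bases} $J\subseteq[m]$ which cover $[m]$, and a list of \emph{rules} $S\to j$, where $j\notin S$ and $S$ is contained in a basis. The \emph{defect} of finitely valued random variables $V_1,\dots,V_m$ is
\[\Delta=\sum_{J\in\cJ}\Big(\sum_{j\in J}H(V_j)-H(V_J)+H(V_{[m]}\mid V_J)\Big)+\sum_{S\to j}H(V_j\mid V_S).\]
\end{mydef}

So the defect is zero when every basis is independent and determines everything, and every rule is a functional dependence.

\begin{mydef}
Let $u$ be a positive vector with $u([m])=1$. A template is \emph{rigid at $u$} if there is a constant $K$ such that, for all $V_1,\dots,V_m$ and all $j$,
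\[\Big|H(V_j)-u_j\sum_iH(V_i)\Big|\leq K\Delta.\]
It \emph{realises $u$} if $u(J)$ has the same value $u_*$ for every basis and, as $L\to\infty$, there are sets $R$ of size $2^{(u_*+o(1))L}$ with maps $r_1,\dots,r_m$ on $R$ such that:

(1) $r_j$ takes at most $2^{(u_j+o(1))L}$ values;

(2) $r_J$ is injective for every basis $J$;

(3) $r_j$ is a function of $r_S$ for every rule $S\to j$.
\end{mydef}

\begin{mylem}
For every real algebraic $\xi$ there are a template, a vector $u$ which it realises and at which it is rigid, and integers $\xi_1,\dots,\xi_m$ with $\xi=\sum_j\xi_ju_j$.
\end{mylem}

The idea is easiest to see for the golden ratio. If a space $E$ with an operator $T$ satisfies $E\cong TE\oplus T^2E$ as a module, then the ranks $s_t$ of $T^t$ satisfy $s_t=s_{t+1}+s_{t+2}$. Every bounded solution of this recurrence is geometric with ratio $(\sqrt5-1)/2$.

\paragraph*{Proof:} The field $\mathbb{Q}(\xi)$ is generated by a Pisot number $\theta$ \cite[Chapter 1]{Salem}. This is an algebraic integer $\theta>1$ whose other conjugates $\theta_2,\dots,\theta_d$ have modulus less than 1. Write
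\[(1-\theta X)\prod_{l=2}^d(1-\theta_lX)=\sum_{i=0}^d\lambda_iX^i.\]
The $\lambda_i$ are integers and $\sum_i\lambda_i\theta^{-i}=0$.

\paragraph{Construction\\}

Let $E$ be a vector space over $\mathbb{F}_2$ with a nilpotent operator $T$ that has $\lfloor L\theta^{-s}\rfloor$ Jordan blocks of size $s$ for each $s\geq1$. Then $T^iE$ has $\lfloor L\theta^{-s-i}\rfloor$ blocks of size $s$, so
\[\dim T^iE=\big(\theta^{1-i}(\theta-1)^{-2}+o(1)\big)L.\]
For each $i$ take $|\lambda_i|$ indices $\rho$, and give them the exponent $i(\rho)=i$ and the sign of $\lambda_i$. Call one of the indices $0$. Let $\mathbf{E}$ be the direct sum of one copy of $E$ for each index, with elements $v=(v_\rho)$.

Let $E^+$ and $E^-$ be the direct sums of the modules $T^{i(\rho)}E$ over the positive and the negative indices respectively. Their numbers of blocks of each size differ by $O(1)$, and all blocks have size $O(\log L)$. So we can identify $E^\pm=E^0\oplus E^\pm_1$ as modules, with $\dim E^\pm_1=o(L)$. Let $\Phi^\pm$ be the set of maps $v\mapsto T^{i(\rho)}v_\rho$ with $\rho$ of sign $\pm$. Together these send $v$ to a point $(g^\pm,g^\pm_1)$ of $E^\pm$. Put $\omega(v)=(g^++g^-,g^+_1,g^-_1)$.

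The \emph{views} of $v$ are the following maps, all of which commute with $T$:
\[v,\qquad T^iv_\rho\ \ (0\leq i\leq d),\qquad v_0+v_\rho\ \ (\rho\neq0),\qquad \omega(v).\]
A \emph{shift pair} is a pair of views $(\phi,\psi)=(T^iv_\rho,T^{i+1}v_\rho)$ with $i<d$.

Let $R=\mathbf{E}\oplus\mathbf{E}$, with elements $(v,v')$. The features will be linear maps on $R$. We take all views of $v$, all views of $v'$, and
\[\ell=v'-Tv,\qquad \ell'=v'-v.\]
For each shift pair we also take $\pi_\psi$, the image of $\phi(v')$ under a fixed linear projection of $T^iE$ onto $T^{i+1}E$.

We write $S\leftrightarrow S'$ for the rules saying that each of these two sets determines every member of the other, and call this an \emph{exchange}. We impose the exchanges
\begin{gather}
\{v\}\leftrightarrow\{v_\rho:\text{all }\rho\},\qquad \{v_0,v_0+v_\rho\}\leftrightarrow\{v_0,v_\rho\}\leftrightarrow\{v_\rho,v_0+v_\rho\},\label{ex1}\\
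\Phi^+\cup\{\omega\}\leftrightarrow\Phi^+\cup\Phi^-\leftrightarrow\Phi^-\cup\{\omega\}\label{ex2}
\end{gather}
among the views of $v$. We also impose
\begin{equation}\label{ex3}
\{v,\ell\}\leftrightarrow\{v,v'\}\leftrightarrow\{v,\ell'\},\qquad \{\phi(v),\ell'\}\leftrightarrow\{\phi(v'),\ell'\},\qquad \{\psi(v),\ell\}\leftrightarrow\{\pi_\psi,\ell\},
\end{equation}
the second for every view $\phi$ and the third for every shift pair. For every view we add the rules $v\to\phi(v)$, $v'\to\phi(v')$ and $\{\phi(v),\ell\}\to\phi(v')$. For every shift pair we add $\{\psi(v),\ell\}\to\phi(v')$ and $\phi(v')\to\pi_\psi$.

All these rules hold on $R$. Each set that occurs in an exchange or on the left of a rule has joint rank equal to the sum of its ranks, up to $o(L)$. If such a set is injective on $R$, we declare it a basis. Otherwise its kernel has dimension $\Omega(L)$, and we complete it to a basis with one new feature, a projection onto that kernel.

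Let $u$ be the limit of the vector of ranks, scaled to have sum 1. After rescaling $L$, the spaces $R$ show that the template realises $u$. The $u_j$ lie in $\mathbb{Q}(\theta)$, and they span it over $\mathbb{Q}$ because of the features $T^iv_0$.

\paragraph{Rigidity\\}

Take any random variables indexed by the features, with defect $\Delta$. Let $P$ and $P'$ be the tuples of variables indexed by the views of $v$ and of $v'$. We build a Markov chain starting from a copy $P_0$ of $P$. Given $P_t$, sample $(P'_t,\ell_t)$ from the law of $(P',V_\ell)$ given $P$. Given $P'_t$, sample $(P_{t+1},\ell'_t)$ from the law of $(P,V_{\ell'})$ given $P'$. Every $P_t$ has the law of $P$.

Write $P_t^\phi$ for the entry of $P_t$ indexed by $\phi$, and put
\[\cL_t=(\ell_s,\ell'_s)_{s<t},\qquad h_t(\phi)=H(P_t^\phi\mid\cL_t).\]
Let $\approx$ denote equality up to $O((t+1)\Delta)$, with a constant depending only on the template.

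Since $\{v,\ell\}$ and $\{v',\ell'\}$ are bases, and $v,v'$ determine their views, each $\ell_t$ or $\ell'_t$ has mutual information $O(\Delta)$ with everything sampled in earlier steps. Hence $I(P_0;\cL_t)\approx0$. The rules also give $H(P_t^\phi\mid P_0^\phi,\cL_t)\approx0$.

Let $S$ be one side of an exchange in \eqref{ex1} or \eqref{ex2}. The amount by which a sum of entropies exceeds the joint entropy can only grow when each variable is enlarged. Enlarging $P_t^\phi$ to $(P_0^\phi,P_t^\phi)$ gives
\[0\leq\sum_{\phi\in S}h_t(\phi)-H(P_t^S\mid\cL_t)\leq\sum_{\phi\in S}H(P_0^\phi)-H(P_0^S)+I(P_0;\cL_t)+\sum_{\phi\in S}H(P_t^\phi\mid P_0^\phi,\cL_t)\approx0.\]
So the sums of $h_t$ over the two sides of such an exchange are $\approx$ equal. With $s_t=h_t(v_0)$, this says that
\[h_t(v_\rho)\approx s_t\quad\text{for all }\rho,\qquad\qquad \sum_{\phi\in\Phi^+}h_t(\phi)\approx\sum_{\phi\in\Phi^-}h_t(\phi).\]
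For a shift pair, the rules make $\phi(v')$ and $\psi(v)$ determine each other given $\ell$. Therefore
\[h_{t+1}(\phi)\approx H(P_t'^{\,\phi}\mid\cL_{t+1})\approx H(P_t^\psi\mid\cL_{t+1})\approx h_t(\psi).\]
It follows that $h_t(T^iv_\rho)\approx s_{t+i}$, and so $\sum_i\lambda_is_{t+i}\approx0$.

The sequence $(s_t)$ is bounded. If $X$ denotes the shift $(s_t)\mapsto(s_{t+1})$, then $1-\theta_lX$ has the inverse $\sum_{i\geq0}\theta_l^iX^i$ on bounded sequences. This inverse preserves bounds of the form $O((t+1)\Delta)$. Applying it for $l=2,\dots,d$ leaves $s_t-\theta s_{t+1}\approx0$. In particular, the variable indexed by $T^iv_\rho$ has entropy $\theta^{-i}s_0+O(\Delta)$.

Up to $O(\Delta)$, the two sides of an exchange have the same sum of entropies, and so do any two bases. Using \eqref{ex1}--\eqref{ex3} and then the bases, these linear relations determine all the remaining entropies. The vector $u$ satisfies the same relations exactly, so the template is rigid at $u$.

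\paragraph{Clearing denominators\\}

Choose a positive integer $q$ such that $q\xi$ is an integer combination of the $u_j$. Add $q-1$ duplicates of every feature. For each duplicate $j'$ of $j$, pick a basis $J\ni j$ and make $(J\setminus\{j\})\cup\{j'\}$ a basis too. This forces $H(V_{j'})=H(V_j)+O(\Delta)$. So both properties are kept, with each $u_j$ divided by $q$, and $\xi$ is now an integer combination.
\eop

\section{The hypergraph}

Fix a template, $u$ and $\xi_1,\dots,\xi_m$ as in Lemma 2. Let $w_j$ be the proportion of bases that contain $j$, so that $u_*=\sum_jw_ju_j$. Let $D\geq2\max_j|\xi_j|$ be a positive multiple of $|\cJ|$ which is large in terms of these data; Section 5.2 says how large. Put
\[B_j=5Dj,\qquad B=B_m,\qquad B^*=\sum_jB_j,\qquad M=B+B^*+2D,\]
and define integers $A_j$ by
\begin{equation}\label{AB}
A_j-D+Dw_j+B_j=M+\xi_j.
\end{equation}
Then $A_1\leq M$, $A_j-A_{j+1}\geq3D$ and $A_m\geq B^*+D$. Finally let $N$ be large in terms of all these numbers and $k$, and put
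\[\Lambda=N-B-M,\qquad\gamma=\frac{2}{N+\xi}.\]

A \emph{shape} is an integer vector $\bM=(M_1,\dots,M_m)$ with $M_1\geq\dots\geq M_m\geq M_{m+1}=0$. Every integer vector with $A_j-2D\leq M_j\leq A_j+1$ for all $j$ is a shape. For $S\subseteq S'\subseteq[m]$ and $0\leq s\leq D$, we will use the shapes
\[W=(A_j-D)_j,\qquad W^S=W+D\one_S,\qquad \bM_s(S,S')=W^S-s\one_{[m]\setminus S'}.\]

\subsection{The tests}

A test will be a 3-hypergraph with three kinds of vertices: \emph{roots}, \emph{centres} and \emph{connectors}. Some roots are called \emph{keys}, and one centre is the \emph{target}. Tests are made from the following parts.

\begin{itemize}
\item A \emph{leaf} at a vertex is an edge formed by that vertex and two new roots.
\item A \emph{branch of height $j$} at a centre $x$ is an edge $\{x,y,z\}$, with a new connector $y$ and a new key $z$, together with $B_j$ leaves at $y$.
\item A \emph{bundle} at $x$ consists of $\Lambda$ branches of height $m$, except that they all use the same $B$ pairs of roots for their leaves.
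\end{itemize}

For a shape $\bM$, let $\Gamma(\bM)$ consist of one centre with $B$ leaves, a bundle, and $M_j-M_{j+1}$ further branches of height $j$ for each $j$. Thus $M_j$ counts the branches outside the bundle that have height at least $j$.

A \emph{supplier of shape $\bM$} at a connector $y$ is an edge $\{x',y,z'\}$, where $z'$ is a new key and $x'$ is the centre of a new copy of $\Gamma(\bM)$. An \emph{$(S,S')$-group} consists of $D$ suppliers, of shapes $\bM_1(S,S'),\dots,\bM_D(S,S')$.

\begin{mydef}
The \emph{test} of a basis $J$ is $\Gamma(W^J)$, with its centre as the target.

The \emph{test} of a rule $S\to j$ is obtained from the test of a fixed basis $J_0$ by making $B$ of its branches of height $m$, outside the bundle, \emph{special}. Put $S'=S\cup\{j\}$. In a special branch, the leaves at the connector are replaced by one $(S,S')$-group and, for each $i\in[m]$, by $B_i/D-\one_{S'}(i)$ different $(\{i\},\{i\})$-groups.
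\end{mydef}

A special branch has at most $B^*$ suppliers. No edge of a test contains two connectors. Only the bundles depend on $N$. So there is a number $Q\geq B$, \emph{independent of $N$}, which bounds the number of centres in a test, the number of pairs of roots used by its leaves, and the degree of each connector.

\begin{mydef}
Let $\Gamma$ be a test and let $K$ be a set of its centres which does not contain the target. The corresponding \emph{piece} consists of $t$ copies of $\Gamma$ which agree on the roots and on $K$, and are otherwise disjoint.
\end{mydef}

The number $t$ is chosen in Section 4 and depends on $N$. The number of pieces does not.

\subsection{The switch}

The next lemma is a form of a theorem of M\"uller \cite{Muller}. We include the short proof of what we need.

\begin{mylem}
Let $k\geq3$ and let $\mathcal{C}$ be a non-empty set of maps from $\{v_1,\dots,v_s\}$ to $[k]$. There is a $k$-hypergraph containing the $v_i$ and an edge $\{o_1,\dots,o_k\}$ with the following property. The maps which extend to a colouring with $o_i\mapsto i$ for all $i$ are exactly those in $\mathcal{C}$.
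\end{mylem}

\paragraph*{Proof:} We can \emph{join} two vertices, forcing their colours to differ, by putting them in an edge with $k-2$ new vertices. By joining a vertex to some of the $o_i$, we can give it any list of allowed colours.

Next we can forbid just the combination that $v$ has colour $a$ and $v'$ has colour $b$. To do so, connect $v$ to $v'$ by a path of joins. If $a\neq b$, its inner vertices have the lists $\{a,c\},\{c,b\}$, where $c\notin\{a,b\}$. If $a=b$, they have the lists $\{a,c\},\{c,c'\},\{c',a\}$, where $a,c,c'$ are distinct.

Finally, to forbid just the map $v_i\mapsto a_i$, add vertices $y_1,\dots,y_s$ with lists $\{1,2,3\}$. Forbid $y_1=1$ and $y_s=3$, and for each $i$ forbid $(y_i,y_{i+1})=(3,1)$ and $(y_i,v_i)=(2,a_i)$. Some $y_i$ must then have colour 2, so $v_i\neq a_i$. Conversely, if $v_i\neq a_i$, use the colours $3,\dots,3,2,1,\dots,1$ with the 2 in position $i$. We do this for every map outside $\mathcal{C}$.
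\eop

For each piece $P$ and each permutation $\pi$ of $[k]$, take a new ordered $k$-tuple of vertices $e_{P,\pi}$, called a \emph{handle}. For each function $\pi\mapsto P(\pi)$, allow the map which gives each $e_{P(\pi),\pi}$ the colours $(\pi(1),\dots,\pi(k))$ and all other handles the colours $(1,\dots,k)$. Apply Lemma 3 to the allowed maps, and add the handles as edges. We call the result the \emph{switch}. Its size does not depend on $N$. In any colouring of it, every ordering of the colours appears on some handle.

\begin{mydef}
The hypergraph $F$ is obtained from the switch as follows. For each handle $e_{P,\pi}=(h_1,\dots,h_k)$, take a new copy of $P$ and add $h_4,\dots,h_k$ to all of its edges. Then, for each key $z$ of this copy, add the edge $\{h_1,h_2,z,h_4,\dots,h_k\}$.
\end{mydef}

Every piece has a colouring in which the centres, connectors and keys get the colours 1, 2 and 3 respectively. So $F$ is $k$-partite.

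\section{The lower bound}

The following argument is taken from Bukh \cite{Bukh2}.

\begin{mylem}
Take $s$ independent uniformly random polynomials of degree at most $d$ in $s$ variables over $\mathbb{F}_q$. The probability that they have more than $d^s$ common zeros is at most $sd^sq^{-d-1}$.
\end{mylem}

\paragraph*{Proof:} Work over the algebraic closure. Suppose that every component of the zero set of the first $i<s$ polynomials has dimension $s-i$. By B\'ezout's inequality there are at most $d^i$ components. On each one, some coordinate $X$ takes infinitely many values. Given the other coefficients of the next polynomial, at most one choice of the coefficients of $1,X,\dots,X^d$ makes it vanish on this component. So the dimension drops at every step, except with the stated probability. In that case B\'ezout's inequality leaves at most $d^s$ zeros.
\eop

Take $R$ and $r_j$ as in Definition 2. Choose primes $q_j=2^{(u_j+o(1))L/D}$ large enough that we may regard $r_j$ as a map into $\mathbb{F}_{q_j}^D$. Let $X$ and $Y$ be two copies of
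\[R\times\prod_j\mathbb{F}_{q_j}^{B+\Lambda+A_j-D}\times\prod_j\mathbb{F}_{q_j}^{B_j}.\]
For a vertex $v$ with first entry $\rho\in R$, its $j$th \emph{short coordinate} $v_j^-$ is its entry in $\mathbb{F}_{q_j}^{B_j}$. Its $j$th \emph{long coordinate} $v_j^+\in\mathbb{F}_{q_j}^{B+\Lambda+A_j}$ is its entry in $\mathbb{F}_{q_j}^{B+\Lambda+A_j-D}$ followed by $r_j(\rho)$.

By \eqref{AB}, $\log|X|=(N+\xi+o(1))L/D$. Choose $L$ so that $n^{1-o(1)}\leq|X|\leq n$, and let $Z$ be a set of size $n$. Then $\prod_jq_j^2=n^{\gamma+o(1)}$.

For each $j\in[m]$ and $z\in Z$, choose independent uniformly random polynomials $f_{j,z},f'_{j,z}$ over $\mathbb{F}_{q_j}$ of degree at most $d$. Let $G$ have as edges the triples $(x,y,z)\in X\times Y\times Z$ with
\[f_{j,z}(x_j^+,y_j^-)=f'_{j,z}(y_j^+,x_j^-)=0\qquad\text{for all }j.\]
The expected number of edges is $n^{3-\gamma+o(1)}$.

Consider the following systems of equations $f_{j,z}=0$, or of equations $f'_{j,z}=0$. The equations of a system use distinct vertices $z$, and in each of them the other argument is fixed arbitrarily.

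(a) $B_j$ equations for a short coordinate.

(b) $B+\Lambda+A_j$ equations for a long coordinate.

(c) $B+\Lambda+A_j-D$ equations for a long coordinate whose last $D$ entries are fixed.

\noindent Fixing some variables of a uniformly random polynomial leaves a uniformly random polynomial in the others, so Lemma 4 applies to each system. There are $n^{O(1)}$ systems, with an exponent independent of $d$, and $q_j=n^{\Omega(1)}$. So for a large constant $d$, with probability at least $1-n^{-3}$, every system has at most $d^N$ solutions. We fix such an outcome with $e(G)\geq n^{3-\gamma-o(1)}$.

\begin{mylem}
There is a constant $t$ with the following property. For every test and every placement of its roots with all keys in $Z$, the copies of the test in $G$ have fewer than $t$ different targets.
\end{mylem}

\paragraph*{Proof:} Call a quantity \emph{known} if the placement of the roots leaves a bounded number of possibilities for it. Every centre and connector shares an edge with a key, so it lies in $X\cup Y$. The edges at any one of these vertices contain distinct vertices of $Z$.

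By (a), all short coordinates of a centre are known, because it has $B$ leaves. For the same reason, the first $j$ short coordinates of the connector of an ordinary branch of height $j$ are known.

Now consider the centre $x$ of a copy of $\Gamma(\bM)$, with first entry $\rho$. Its leaves, bundle and branches give $B+\Lambda+M_j$ equations for $x_j^+$ in which the other argument is known. By (b), $x_j^+$ and hence $r_j(\rho)$ are known if $M_j\geq A_j$. By (c), $x_j^+$ is also known if $M_j\geq A_j-D$ and $r_j(\rho)$ is known.

In the test of a basis $J$, it follows that $r_J(\rho)$ is known. Hence so is $\rho$, and then so is every long coordinate. Thus the target is known.

In the test of a rule $S\to j$, the centre of a supplier in the $(S,S')$-group has known long coordinates for $i\in S$. By the rule, the same is then true for $j$. In an $(\{i\},\{i\})$-group, the $i$th long coordinate is known. So for every $i$, the connector of a special branch has $B_i$ suppliers with known $i$th long coordinate, and its short coordinates are known by (a). A special branch therefore does the work of a branch of height $m$, and the target is known as before.
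\eop

This is the $t$ used to define the pieces. So $G$ contains no piece with its keys in $Z$.

Add $k-3$ further parts of size $n$, and extend each edge of $G$ in every possible way by one vertex from each. Suppose that the resulting $k$-hypergraph contains $F$. This colours the switch, so some handle $(h_1,\dots,h_k)$ has $h_1\in X$, $h_2\in Y$, $h_3\in Z$, and its other vertices in the new parts. The piece attached to this handle then lies in $G$ with its keys in $Z$, which is impossible. Hence $ex(n,F)\geq n^{k-\gamma-o(1)}$.
\eop

\section{The upper bound}

\subsection{Random copies}

Put $\varepsilon=1/(100Q)$. In this subsection and the next, $G$ is a 3-partite 3-hypergraph with parts of size at most $n$ and with at least $n^{3-\varepsilon}$ edges.

To \emph{grow} a hypertree in $G$, start at the vertex in a given part of a uniformly random edge. Then repeatedly attach to an existing vertex a uniformly random edge containing it. Each edge obtained is uniformly distributed. Given any one vertex, the edges at that vertex are independent and uniform among those containing it.

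At most $3n^{5/2}$ edges contain a pair that lies in fewer than $n^{1/2}$ edges. So with probability $1-O(n^{-\varepsilon})$, a hypertree of bounded size is grown injectively and misses any given bounded set.

\begin{mylem}
Let $v$ be the vertex in a given part of a uniformly random edge. Given $v$, choose independently at most $Q$ uniformly random edges at $v$, and $l\geq0$ further vertices. Each further vertex is uniform in a set $Z_v\subseteq Z$, where $Z$ is fixed, $|Z_v|\geq\varrho|Z|$ and $\varrho^{-l}\leq n^{3/4}$. Let $\Omega$ list all the vertices so chosen, apart from $v$. If $S$ is a set of at most $n^{1/10}$ vertices which is conditionally independent of $v$ given $\Omega$, then $\mathbb{P}(v\in S)=O(n^{-\varepsilon})$.
\end{mylem}

\paragraph*{Proof:} The degree of $v$ is below $n^{2-2\varepsilon}$ with probability at most $n^{-\varepsilon}$. Suppose that $s$ edges are chosen. Any outcome $(v,\Omega)$ in which the degree is not this small has probability at most $n^{\varepsilon-1}n^{(2\varepsilon-2)s}(\varrho|Z|)^{-l}$. There are at most $n^{2s}|Z|^l$ values of $\Omega$. So these outcomes contribute at most $n^{1/10+\varepsilon-1+2Q\varepsilon+3/4}\leq n^{-1/10}$.
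\eop

\begin{mydef}
A \emph{skeleton} of a test is an injective placement of its roots and centres with two properties. Every edge without a connector is sent to an edge. For every connector, at least $n^{1/10}$ choices of its image would send all of its edges to edges.
\end{mydef}

Suppose that $t$ skeletons agree on the roots and on $K$, and are otherwise disjoint. Since no edge contains two connectors, we can choose the connectors greedily, avoiding any bounded set. This gives a copy of the corresponding piece.

\subsection{Every choice of roles admits some piece}

\begin{mylem}
Let $Z$ be one of the parts of $G$. If $G$ contains no piece with its keys in $Z$, then $e(G)\leq|Z|\,n^{2-\gamma}(\log n)^{O(1)}$.
\end{mylem}

\paragraph*{Proof:} Let $(x,y,z)$ be a uniformly random edge, written with $z\in Z$ and with the other two vertices in random order. Put
\[a=H(x)=H(y),\qquad\kappa=H(x)+H(y)+H(z)-H(x,y,z).\]
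We will prove that
\begin{equation}\label{goal}
a\leq\tfrac12(N+\xi)\kappa+O(\log\log n).
\end{equation}
This suffices, since it gives $\log(2e(G))=2a+H(z)-\kappa\leq(2-\gamma)\log(2n)+\log|Z|+O(\log\log n)$.

\paragraph{The roots determine the target\\}

Grow a random copy of a test from a target distributed as $x$, always putting keys in $Z$. Only the bundles are not hypertrees. For a bundle at a centre, grow one branch of height $m$ and keep only the roots $\mathcal{E}$ of its leaves. Then choose the $\Lambda$ keys independently from the law of that branch's key, given the centre and $\mathcal{E}$.

Each branch of the bundle then has the law of an ordinary branch. Each of its keys can be generated by first choosing a fresh connector, and then a uniform third vertex. So the roots and centres are still distinct with probability $1-O(n^{-\varepsilon})$. Apply Lemma 6 with $l=0$ to each connector, taking $S$ to be the set of its possible images whenever that set is small. This shows that we obtain a skeleton with probability $1-O(n^{-\varepsilon})$.

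Skeletons with given roots have only $O(1)$ different targets. Otherwise, regard each skeleton as a set of pairs (centre, image) and apply the sunflower lemma \cite{ER}. We get arbitrarily many skeletons that agree on some set $K$ of centres, and differ pairwise at every other centre, including the target. Outside $K$, the centres of each meet those of at most $Q^2$ others. So $t$ of them give a piece, a contradiction. Hence, for every test,
\begin{equation}\label{det}
I(\text{target};\text{roots})\geq a-O(1).
\end{equation}
From now on, a leaf, branch or supplier appearing inside $I(\cdot)$ stands for its list of roots.

\paragraph{The information in a branch\\}

Let $\mathcal{A}$ be conditionally independent of $(x,z)$ given $y$. Since $\kappa=I(x;z)+I(y;x,z)$,
\begin{equation}\label{pass}
I(x;z,\mathcal{A})=I(x;z)+I(x,z;\mathcal{A})-I(z;\mathcal{A})=\kappa-I(y;x,z\mid\mathcal{A})-I(z;\mathcal{A}).
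\end{equation}
Let $\delta_s$ be the information about a vertex in one leaf, given $s$ other leaves at that vertex. Then $\kappa\geq\delta_0\geq\delta_1\geq\cdots$. Define numbers $c_j\geq0$, and $C,\delta,\tau$, by
\[c_1+\dots+c_j=\kappa-\delta_{B_j},\qquad C=c([m]),\qquad\delta=\delta_B=\kappa-C,\qquad\tau=|C-\delta|.\]
In the construction of Section 4, $c_j$ corresponds to $\log q_j$.

For $B_{j-1}\leq s<B_j$ we have $\delta_s\leq\delta+c_j+\dots+c_m$. So the information in $B$ leaves is
\[\sum_{s<B}\delta_s\leq g:=B\delta+\sum_jB_jc_j.\]

By \eqref{pass}, a branch of height $j$ has information $c_1+\dots+c_j-I(z;\text{its leaves})$ about its centre. The subtracted term grows with $j$. So raising a branch from height $j-1$ to $j$, by adding leaves, adds at most $c_j$ to its information. For $j=1$ this means creating the branch. By \eqref{dim}, the bound still holds when we condition on other parts attached to the same centre.

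Now let $\mathcal{B}$ denote $B$ leaves at $x$, and let $(\mathcal{E},z_1,\dots,z_\Lambda)$ be a bundle at $x$. The $z_i$ are conditionally independent given $(x,\mathcal{E})$, so
\[I(x;\mathcal{E},z_1,\dots,z_\Lambda\mid\mathcal{B})\leq I(x;\mathcal{E}\mid\mathcal{B})+\Lambda I(x;z_1\mid\mathcal{E},\mathcal{B})\leq\Lambda I(x;z_1,\mathcal{E}\mid\mathcal{B}).\]
The last mutual information is at most $C$ by the previous paragraph. It is also at most $\delta$, since a branch tells us no more than its first edge would as a leaf. So given $\mathcal{B}$, and any other branches, the bundle has information at most $\Lambda\min(C,\delta)=\Lambda(\kappa-\tau)/2$.

Let $f(\bM)$ be the information about the centre of $\Gamma(\bM)$ in its roots, and put
\[\hat f(\bM)=g+\Lambda(\kappa-\tau)/2+\sum_jM_jc_j,\qquad\gap(\bM)=\hat f(\bM)-f(\bM).\]
We can pass from a shape to any larger one by raising one branch at a time. This gives two facts.

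(i) Both $f$ and $\gap$ are non-negative and non-decreasing.

(ii) If $\bM\leq\bM'$, then $f(\bM+\one_{\{j\}})-f(\bM)\geq f(\bM'+\one_{\{j\}})-f(\bM')$, whenever all four vectors are shapes.

\noindent For (ii), both sides are the information gained by raising a branch of height $j-1$. The other branches in $\bM'$ extend the other branches in $\bM$, so \eqref{dim} applies.

\paragraph{The tests of the bases\\}

We collect all error terms in
\[\sigma=\sum_{J\in\cJ}\gap(W^J)+B^*\tau+\log\log n.\]
By \eqref{det}, $a\leq\hat f(W^J)-\gap(W^J)+O(1)$. By \eqref{AB}, the average of $\hat f(W^J)$ over the bases is
\[B\delta+MC+\sum_j\xi_jc_j+\Lambda(\kappa-\tau)/2.\]
Both $\delta$ and $C$ are at most $(\kappa+\tau)/2$, and we may assume $\Lambda\geq B+M+\xi+2B^*$. Therefore
\begin{equation}\label{main}
a\leq\tfrac12(N+\xi)\kappa+\Big(\sum_j\xi_jc_j-\xi C\Big)-\frac{\sigma}{|\cJ|}+O(\log\log n).
\end{equation}
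It remains to bound the bracket by $\sigma/|\cJ|$. Below, $K_1,K_2,\dots$ depend only on the template and the $\xi_j$, and \emph{not on $D$ or $N$}.

\paragraph{The tests of the rules\\}

Fix a rule $S\to j$, and put $S'=S\cup\{j\}$ and $\eta=f(W^S+\one_{\{j\}})-f(W^S)$. We show that $D\eta$ is at most a constant times $\sigma$.

Consider a supplier $\{x',y,z'\}$ of shape $\bM$. Adding a branch of height $m$ turns $\bM$ into $\bM+\one$, and the pair $(y,z')$ says at least as much about $x'$ as such a branch. So by \eqref{pass}, the supplier has information at most
\[\kappa-f(\bM+\one)+f(\bM)\]
about $y$. For $\bM_s=\bM_s(S,S')$ we have $\bM_s+\one=\bM_{s-1}+\one_{S'}$. By (i) and (ii), $f(\bM_s+\one)\geq f(\bM_{s-1})+\eta$. We sum over $s=1,\dots,D$, and use $\gap(\bM_0)=\gap(W^S)\leq\sigma$, which holds because $S$ lies in a basis. The $(S,S')$-group therefore has information at most
\[D\kappa-f(\bM_0)+f(\bM_D)-D\eta\leq D\delta+Dc(S')+\sigma-D\eta.\]
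In the same way, an $(\{i\},\{i\})$-group has information at most $D\delta+Dc_i+\sigma$.

Let $\mathcal{A}$ denote all the suppliers of a special branch, and let $b\leq B^*$ be their number. They form at most $5m^2+1$ groups, so
\begin{equation}\label{sup}
I(y;\mathcal{A})\leq b\delta+\sum_iB_ic_i-D\eta+K_1\sigma.
\end{equation}

Let $\mathcal{B}$ now denote $B$ fresh leaves at $y$. Each supplier contains a branch of height $m$ at $y$, since its centre has $B$ leaves. Also, $\Gamma(W^{J_0})$ contains $B$ leaves and $b$ branches of height $m$ outside the bundle. Its remaining parts add at most $\hat f(W^{J_0})-g-bC$ to their information. Hence
\[I(y;\mathcal{A},\mathcal{B})\geq g+bC-\gap(W^{J_0})\geq g+b\delta-\sigma.\]
Subtracting \eqref{sup} gives $I(y;\mathcal{B}\mid\mathcal{A})\geq B\delta+D\eta-K_2\sigma$. By \eqref{dim}, a single leaf carries at least a $1/B$ share of this. So by \eqref{pass}, a special branch has information at most
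\[C-(D\eta-K_2\sigma)/B\]
about the target. The test of the rule has $B$ special branches in place of $B$ branches of height $m$. So \eqref{det} gives
\[a-O(1)\leq\hat f(W^{J_0})-D\eta+K_2\sigma\leq a+\sigma-D\eta+K_2\sigma.\]
Using (ii) once more, we conclude that
\begin{equation}\label{rule}
f(W^{S'})-f(W^S)\leq D\eta\leq K_3\sigma.
\end{equation}

\paragraph{Recovering the template\\}

Let $\mathcal{W}$ be the roots of a random $\Gamma(W)$ with centre $x$. For each $j$, raise $D$ of its branches of height $j-1$ to height $j$, and let $V_j$ be the new roots. Different $j$ use different branches, so the $V_j$ are conditionally independent given $(x,\mathcal{W})$. Moreover,
\[\varphi(S):=I(x;V_S\mid\mathcal{W})=f(W^S)-f(W).\]
If $S$ lies in a basis, then $|\varphi(S)-Dc(S)|\leq\sigma$ by (i). For a basis $J$ we have $\varphi([m])-\varphi(J)\leq\sigma$ by \eqref{det}. For a rule we have $\varphi(S')-\varphi(S)\leq K_3\sigma$ by \eqref{rule}.

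To turn these informations into entropies, apply Lemma 1 to each pair $(x,V_j)$, for each value of $\mathcal{W}$. Given $\mathcal{W}$, we can take the resulting $U_1,\dots,U_m$ and $x$ to be mutually independent. With $U=U_{[m]}$,
\[H(V_S\mid\mathcal{W},U)=I(x;V_S,U_S\mid\mathcal{W})=\varphi(S)+I(x;U_S\mid V_S,\mathcal{W}).\]
By \eqref{dim}, the last term is at most $\sum_jI(x;U_j\mid V_j,\mathcal{W})\leq2m\sigma$. So, on average over the values of $(\mathcal{W},U)$,
\begin{equation}\label{defect}
\Delta\leq K_4\sigma\qquad\text{and}\qquad|H(V_j\mid\mathcal{W},U)-Dc_j|\leq K_4\sigma.
\end{equation}
Apply rigidity for each value of $(\mathcal{W},U)$ and average. This gives $|Dc_j-u_jDC|\leq K_5\sigma$, and therefore
\[\Big|\sum_j\xi_jc_j-\xi C\Big|\leq K_6\sigma/D.\]
We take $D\geq K_6|\cJ|$. Then \eqref{main} implies \eqref{goal}.
\eop

\subsection{Some choice of roles admits every piece}

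\begin{mydef}
An ordered edge $(h_1,h_2,h_3)$ of a 3-hypergraph \emph{supports} a piece if, for every set of at most $|V(F)|$ vertices, there is a copy of the piece that avoids this set and in which every key forms an edge with $h_1,h_2$. An ordered edge $(h_1,\dots,h_k)$ of a $k$-hypergraph supports the piece if $(h_1,h_2,h_3)$ does so in the link of $\{h_4,\dots,h_k\}$.
\end{mydef}

The bundles were designed for the next lemma. A test uses only boundedly many pairs of roots for its leaves, so its one expensive demand is that a centre be compatible with about $N$ keys. At density $p$ we can always find two parts between which this costs only a factor $p^{1/3}$ per key.

\begin{mylem}
Let $p=n^{-2.1/N}$, and let $G$ be a 3-partite 3-hypergraph with parts of size $n$ and at least $pn^3$ edges. Then at least $n^{3-O(1/N)}$ ordered edges of $G$ support every piece.
\end{mylem}

\paragraph*{Proof:} Call a set of vertices \emph{large} if it has size $n^{1-O(1/N)}$. We first allow ourselves to reserve a bounded set of vertices, which the copies may use. For this we need only $e(G)=\Omega(pn^3)$.

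\paragraph{Reserving the leaves\\}

We shrink the three parts in turn to large sets $U_1,U_2,U_3$, keeping the density $\Omega(p)$. To shrink $U_i$, first keep only the vertices with at least half the average degree. They form a large set, and each has degree $n^{2-O(1/N)}$.

Now choose $Q$ random pairs from the other two parts of $G$. In expectation, a large set of the kept vertices form an edge with all $Q$ pairs. Outcomes in which the pairs meet each other, or meet earlier reserved pairs, contribute $O(1)$ to this expectation. So we can reserve $Q$ disjoint pairs and replace $U_i$ by such a large set. The density falls by a factor of at most 2.

Now every vertex of $U_i$ forms an edge with each of the $Q$ pairs reserved for $U_i$. These pairs will serve for all the leaves of a piece.

\paragraph{Finding a dense pair of parts\\}

Within $U_1\times U_2\times U_3$, repeatedly delete the edges at any vertex or pair that lies in less than $1/12$ of the original average number of edges for its type. At least half the edges survive. Call two vertices \emph{neighbours} if they lie in a surviving edge; the set of third vertices of such edges is then large.

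We claim that there are large sets $X$ and $Z$, inside two different $U_i$, such that every vertex of $Z$ has $\Omega(p^{1/3}|X|)$ neighbours in $X$.

For a non-isolated $v\in U_3$, let $N_1(v)\subseteq U_1$ and $N_2(v)\subseteq U_2$ be its sets of neighbours. They are large, and the link of $v$ is a graph between them with $\Omega(p|U_1||U_2|)$ edges. Suppose that one of these graphs has density at least $p^{1/3}$. Then we take $X=N_1(v)$, and let $Z$ consist of the vertices of $N_2(v)$ with degree at least $p^{1/3}|X|/2$ in it.

Otherwise, every such $v$ has $|N_1(v)||N_2(v)|=\Omega(p^{2/3}|U_1||U_2|)$. Then for some $i\in\{1,2\}$, at least half of these vertices have $|N_i(v)|=\Omega(p^{1/3}|U_i|)$. We let them form $Z$, and take $X=U_i$. This proves the claim.

Let $Y$ be the remaining one of the $U_i$. There are $n^{3-O(1/N)}$ surviving edges $(h_1,h_2,h_3)\in X\times Y\times Z$. For at least half of them, the set $Z'$ of vertices of $Z$ that form a surviving edge with $h_1,h_2$ is large. We call these ordered edges \emph{good}.

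\paragraph{Embedding a piece\\}

Fix a good edge. By the claim, there is $\varrho=\Omega(p^{1/3})$ such that the set $X'$ of vertices of $X$ with at least $\varrho|Z'|$ neighbours in $Z'$ is large. The surviving edges in $X'\times Y\times Z'$ form a hypergraph $G'$ with $n^{3-O(1/N)}\geq n^{3-\varepsilon}$ edges.

Consider the piece given by a test $\Gamma$ and a set $K$. We place $\Gamma$ at random, with centres in $X'$, connectors in $Y$ and keys in $Z'$.

\begin{itemize}
\item The roots of the leaves go to the reserved pairs.
\item The target and the edges at the connectors of special branches form a hypertree. We grow it in $G'$.
\item Every other key goes to a uniformly random neighbour in $Z'$ of its centre. There are at most $\Lambda+A_1\leq N$ such keys for each centre.
\end{itemize}

An ordinary connector has a large set of possible images, since it needs only to lie in $Y$ and complete a pair of neighbours to an edge. Lemma 6 deals with the connectors of special branches. So with probability $1-o(1)$ we obtain a skeleton, and it misses any given bounded set of unreserved vertices.

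Now take $t$ such placements, conditionally independent given the images of the roots and of $K$. Let $v$ be a centre outside $K$ in one of them. Given its keys and the other vertices of its hypertree edges, $v$ is independent of the other placements. Also $\varrho^{-N}=O(n^{0.7})$. So by Lemma 6, with probability $1-o(1)$, $v$ is not a centre of any other placement.

Thus there are $t$ skeletons which agree on the roots and on $K$, and are otherwise disjoint. They give a copy of the piece, with its keys in $Z'$, that avoids any given bounded set of unreserved vertices.

\paragraph{Removing the reservation\\}

Run the whole argument $\lfloor\sqrt n\rfloor$ times, each time deleting the vertices reserved earlier. This removes only $O(n^{5/2})$ edges. Each run has $n^{3-O(1/N)}$ good ordered edges, out of at most $6n^3$. So $n^{3-O(1/N)}$ ordered edges are good in more than $|V(F)|$ runs. A set of at most $|V(F)|$ vertices misses the reserved set of one of those runs. Hence these edges support every piece.
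\eop

\paragraph{Finishing the proof of Theorem 1\\}

Let $p=n^{-\gamma}(\log n)^{K}$, where the constant $K$ exceeds the exponent in Lemma 7. As $N$ is large, $p\geq n^{-2.1/N}$. Let $G$ be a $k$-hypergraph with $n$ vertices and at least $K'pn^k$ edges, where $K'$ is large in terms of $k$. We show that $G$ contains $F$.

Pass to a $k$-partite subhypergraph with a $k!/k^k$ share of the edges, and pad its parts to size $n$ with isolated vertices. By repeated deletion we can arrange that $G$ is non-empty, and that every subset of an edge of size $s$, where $0\leq s<k$, lies in at least $2pn^{k-s}$ edges.

First, \emph{every ordering of every edge supports some piece}. Let $(h_1,\dots,h_k)$ be an ordered edge. Work in the link of $\{h_4,\dots,h_k\}$, and restrict the part containing $h_3$ to the set $Z$ of vertices that form an edge with $h_1,h_2$. Then $|Z|\geq2pn$, and at least $2p|Z|n^2$ edges remain. If no piece were supported, deleting a bounded set of vertices would destroy all copies of all pieces with keys in $Z$. This would leave at least $p|Z|n^2\geq n^{3-\varepsilon}$ edges, contradicting Lemma 7.

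Second, at least $pn^{k-3}$ tuples from the last $k-3$ parts lie in an edge, and Lemma 8 applies to the link of each. After renumbering the first three parts, we get $n^{k-O(1/N)}$ edges which \emph{support every piece when ordered by their parts}.

For each of these edges and each permutation $\pi$, choose a piece $P(\pi)$ that the edge supports when its vertices are listed from the parts $\pi(1),\dots,\pi(k)$. A constant proportion of the edges give the same function $\pi\mapsto P(\pi)$.

Let $s$ be the number of vertices of the switch. By a theorem of Erd\H{o}s \cite{Erdos}, a $k$-hypergraph on $kn$ vertices with no complete $k$-partite subhypergraph with parts of size $s$ has $O(n^{k-1/s^{k-1}})$ edges. Since $s$ does not depend on $N$, and $N$ is large, the edges with our chosen function contain such a subhypergraph.

Embed the switch in it, using the colouring given by $\pi\mapsto P(\pi)$. Each handle $e_{P,\pi}$ is sent to an ordered edge that supports $P$. So we can attach the pieces one at a time, each avoiding all the vertices already used. This is a copy of $F$.

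Hence $ex(n,F)=O(n^{k-\gamma}(\log n)^K)$. Together with Section 4, this proves Theorem 1.
\eop

\section{Undecidability}

A matroid on $[m]$ is \emph{almost entropic} if its rank function is a limit of functions of the form $S\mapsto H(V_S)$. Such limits form a closed convex cone. Yashfe \cite{Yashfe} proved that no algorithm decides whether a finite matroid is almost entropic. A matroid has this property exactly when all its components do. So the same is true for connected matroids with at least two elements.

\paragraph*{Proof of Theorem 2:} Given such a matroid, form the template whose bases are those of the matroid, with a rule $S\to j$ whenever $j\notin S$ and $S\cup\{j\}$ is a circuit. Put $u_j=1/m$ and $\xi_j=0$, and build $F$ as in Section 3. The lower bounds required of $D$, $N$ and $t$ are all effective, so $F$ and $\alpha=k-2/N$ can be computed from the matroid. The bracket in \eqref{main} vanishes, so the upper bound holds without any appeal to rigidity.

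\subparagraph{The matroid is almost entropic:} We check that the template realises $u$. Take random variables whose entropy function is within $\zeta$ of the rank function. Let $R_0$ consist of all sequences of $L$ outcomes with one fixed empirical distribution, which tends to their law. Let $r_j$ read off the $j$th variable in each term.

The map $r_S$ takes $2^{(H(V_S)+o(1))L}$ values on $R_0$, and the permutations of the terms act transitively on them. So for a rule $S\to j$, each value of $r_S$ occurs with $2^{O(\zeta L)}$ values of $r_j$. Keep one of these at random. In the same way, for each basis $J$, keep one random element with each value of $r_J$. Each element of $R_0$ survives all these choices with probability $2^{-O(\zeta L)}$.

Letting $\zeta$ tend to 0 slowly and rescaling $L$, we get the sets required in Definition 2. By Section 4, $F$ has exponent $\alpha$.

\subparagraph{The matroid is not almost entropic:} We claim that there is $\zeta>0$ such that $\Delta\geq\zeta\sum_jH(V_j)$ for all random variables. If not, the cone contains a function $h$ with zero defect and $\sum_jh(\{j\})=1$. Any two elements of a connected matroid can be exchanged between two bases, so $h(\{j\})=1/m$ for all $j$. The bases give $h(S)=|S|/m$ for independent sets. The rules then show that $mh$ is the rank function, a contradiction.

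By \eqref{defect}, the claim gives $\sigma=\Omega(C)$. Since also $\sigma\geq\tau$ and $\kappa\leq2C+\tau$, we have $\sigma=\Omega(\kappa)$. So \eqref{main} proves Lemma 7 with $\gamma=2/N$ replaced by some $\gamma'$ with $2/N<\gamma'<2.1/N$. The rest of Section 5 now gives $ex(n,F)\leq n^{k-\gamma'+o(1)}$, so $F$ does not have exponent $\alpha$.

An algorithm as in Theorem 2 would therefore contradict Yashfe's theorem.
\eop

\paragraph*{Remarks:\\}

\subparagraph{The error term:} We determine $ex(n,F)$ only up to a factor $n^{o(1)}$. This is enough to rule out every rational exponent when $\xi$ is irrational. We do not know whether $ex(n,F)=\Theta(n^{k-\gamma})$.

\subparagraph{The case $k=2$:} Our proof does not settle the original conjecture for graphs. It uses the third vertex of an edge in two ways. The keys make the equations at a vertex independent, and the switch needs three colours, since a connected bipartite graph has essentially one colouring.

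\begin{thebibliography}{99}
\bibitem{Bukh} B. Bukh. Random algebraic construction of extremal graphs. \emph{Bull. London Math. Soc.}, 47:939--945, 2015.
\bibitem{Bukh2} B. Bukh. Extremal graphs without exponentially small bicliques. \emph{Duke Math. J.}, 173, 2024.
\bibitem{BC} B. Bukh and D. Conlon. Rational exponents in extremal graph theory. \emph{J. Eur. Math. Soc.}, 20:1747--1757, 2018.
\bibitem{CJ} D. Conlon, O. Janzer, T. Jiang, J. Kim, J. Lee, H. Liu, S. Longbrake and L. Yepremyan. A proof of the rational exponents conjecture. arXiv:2610.18713, 2026.
\bibitem{Erdos} P. Erd\H{o}s. On extremal problems of graphs and generalized graphs. \emph{Israel J. Math.}, 2:183--190, 1964.
\bibitem{ER} P. Erd\H{o}s and R. Rado. Intersection theorems for systems of sets. \emph{J. London Math. Soc.}, 35:85--90, 1960.
\bibitem{Fitch} M. Fitch. Rational exponents for hypergraph Turan problems. \emph{J. Comb.}, 10, 2019.
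\bibitem{Frankl} P. Frankl. All rationals occur as exponents. \emph{J. Combin. Theory Ser. A}, 42:200--206, 1986.
\bibitem{FG} Z. F\"uredi and D. Gerbner. Hypergraphs without exponents. arXiv:1906.06657, 2019.
\bibitem{FS} Z. F\"uredi and M. Simonovits. The history of degenerate (bipartite) extremal graph problems. In \emph{Erd\H{o}s Centennial}, 2013. arXiv:1306.5167.
\bibitem{KT} A. Kupavskii and N. Terekhov. Almost entropic matroids and $(k,L)$-systems. arXiv:2610.27892, 2026.
\bibitem{LE} C. T. Li and A. El Gamal. Strong functional representation lemma and applications to coding theorems. \emph{IEEE Trans. Inform. Theory}, 64, 2018. arXiv:1701.02827.
\bibitem{LL} H. Li and X. Liu. Turing universality, computability, and incompleteness in hypergraph Tur\'an theory. arXiv:2609.04295, 2026.
\bibitem{LD} C. Liu and J. Dai. Rational Tur\'an exponents of a single $k$-uniform hypergraph. arXiv:2611.07290, 2026.
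\bibitem{Muller} V. M\"uller. On colorings of graphs without short cycles. \emph{Discrete Math.}, 26:165--176, 1979.
\bibitem{RS} I. Z. Ruzsa and E. Szemer\'edi. Triple systems with no six points carrying three triangles. In \emph{Combinatorics (Keszthely, 1976)}, pages 939--945, 1978.
\bibitem{Salem} R. Salem. \emph{Algebraic Numbers and Fourier Analysis}. Heath, 1963.
\bibitem{Szegedy} B. Szegedy. An information theoretic approach to Sidorenko's conjecture. arXiv:1406.6738, 2014.
\bibitem{Yashfe} G. Yashfe. On the recognition problem for limits of entropy functions. arXiv:2509.06302, 2025.
\bibitem{ZY} Z. Zhang and R. W. Yeung. On characterization of entropy function via information inequalities. \emph{IEEE Trans. Inform. Theory}, 44:1440--1452, 1998.
\end{thebibliography}
\end{document}
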